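\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On the instability of liquid ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ideal liquid that fills an ellipsoid can circulate along elliptical streamlines with uniform vorticity.
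Such flows model tidally deformed planetary cores and, when the boundary is a free surface held by self-gravitation, they are the ellipsoids of Dedekind and Riemann.
We study their stability for arbitrary axes and rotation rates.
Restricted to the boundary, the linearized problem in degree $n$ becomes an exact Galerkin truncation of the plane-wave theory of the elliptical instability.
This yields the limit distribution of the Floquet multipliers.
We also show that every growing mode is the first term of a convergent series solving the nonlinear equations.
In a rigid container, the flow is linearly stable when its absolute vorticity lies inside an explicit interval, and nonlinearly unstable in the energy norm outside the closure of this interval.
The instability persists with a free surface. In particular, every triaxial Dedekind ellipsoid is nonlinearly unstable.
\end{abstract}

\maketitle

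\section{Introduction}
\subsection{The physical question}
A rotating liquid body that is deformed by tides, or by its own gravity, is ellipsoidal to a first approximation.
Let $a_1>a_2$ and $a_3$ be its semi-axes, and let the figure turn about the third axis with angular velocity $\Omega$.
In the frame of the figure, the simplest internal motion is
\begin{equation}\label{eq:flow}
u_0(X)=\gamma\,(-qX_2,\;q^{-1}X_1,\;0),\qquad q=a_1/a_2>1,\quad \gamma\neq0 .
\end{equation}
In a rigid container, this is a solution of the Euler equations for all values of the parameters.
For special values, it is also a solution with a free surface under self-gravitation.
These are the Riemann ellipsoids of type S \cite{Rie61,Cha69}, which are named after Dedekind when $\Omega=0$.

The question of their stability goes back to Riemann, who allowed only perturbations that keep the velocity linear (see also \cite{FL01}).
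Many of these flows pass that test, including all Dedekind ellipsoids.
However, elliptical streamlines can amplify short inertial waves by parametric resonance \cite{Pie86,Bay86,Cra89,Wal90}.
This \emph{elliptical instability} has been studied in two ways \cite{Ker02}.
The local theory follows a plane wave, and bounds from below the norm of the linear evolution \cite{FV91,LH91}.
The global theory computes polynomial normal modes, numerically up to some degree or by expansion near a resonant spheroid \cite{GP92,BBO16,VC17}.
Using both, Lebovitz and Lifschitz found that most ellipsoids of type S should be unstable \cite{LL96a,LL96b}.

Neither approach proves that a general ellipsoid has a growing mode, or that small perturbations reach a finite amplitude.
The global computations cover only part of the parameter space.
The wave packets of the local theory need a shorter wavelength for each longer time interval, and the linearized operator is not normal, so they do not locate its eigenvalues.
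The usual criteria for nonlinear instability in a fixed domain \cite{FSV97,Gre00,LZ13} start from an unstable eigenvalue or a spectral gap.
To our knowledge, both questions were open for general axes.

Our aim is to answer them. The answer depends on the ratio $w$ of the absolute vorticity to $\gamma$, and on two thresholds:
\begin{equation}\label{eq:w}
w=s+\frac{2\Omega}{\gamma},\qquad w_-=\frac{s-\sqrt{s^2+12}}{2},\qquad w_+=\frac1q,\qquad\text{where } s=q+\frac1q .
\end{equation}
If $w\notin[w_-,w_+]$, there are growing modes in every large degree and the flow is nonlinearly unstable, with a rigid wall as well as with a free surface.
If $w_-<w<w_+$, the flow in a container is linearly stable.
The third axis plays no role in this criterion.

\subsection{A first look at the equations}
In Lagrangian variables, the liquid occupies the unit ball.
The linearized problem is then the Poincar\'e problem of rotating fluids, for a Euclidean metric that depends periodically on time.
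It preserves polynomials \cite{Car22,Leb89,BR17}.

We start from an idea of Colin de Verdi\`ere and Vidal \cite{CV24}.
They analyse the Poincar\'e problem through its reduction to the boundary, and they show that, in an ellipsoid, the pressure of a mode of degree $n$ restricts to a spherical harmonic of degree $n+1$.
This fact lets us couple the modes to a free surface one degree at a time.
We then apply the same reduction to the velocity.
In each degree, restriction to the sphere is a multiple of an isometry.
It turns the global problem into a truncation of the local one, in which the boundary point plays the role of the wave vector.
The two problems agree on a subspace of codimension $O(n)$ in a space of dimension about $n^2$.
For a constant metric, the problem is self-adjoint and the distribution of eigenvalues was found by microlocal methods in \cite{CV23}.

The results are stated in \S\ref{sec:affine}, and the reduction to the boundary is carried out in \S\ref{sec:boundary}.
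The thresholds \eqref{eq:w} are computed in \S\ref{sec:explicit}.
Nonlinear solutions are constructed in \S\ref{sec:nonlinear}, and \S\ref{sec:riemann} deals with the Riemann ellipsoids.
Two appendices collect the estimates that we need.

\section{Affine flows and their perturbations}\label{sec:affine}
Let $B\subset\R^3$ be the unit ball and $S^2$ its boundary.
An \emph{affine flow} is a motion $X=F(t)x$, $x\in B$, such that $\det F$ is a positive constant and $S=F^t\ddot F$ is symmetric.
The second condition says that the acceleration is a gradient.
It is equivalent to
\[ F^t\dot F-\dot F^tF=c\,\wedge \]
for a constant vector $c\in\R^3$.
\emph{We always assume that the metric $g=F^tF$ is smooth and $T$-periodic.}
Then $N=F^t\dot F=\frac12(\dot g+c\,\wedge)$ and $S=\dot N-N^tg^{-1}N$ are $T$-periodic too.

Let $R_\theta$ be the rotation of angle $\theta$ about $e_3$, and let $A=\diag(a_1,a_2,a_3)$.
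The flow \eqref{eq:flow} corresponds to
\begin{equation}\label{eq:S}
F=R_{\Omega t}AR_{\gamma t},\qquad g=R_{-\gamma t}A^2R_{\gamma t},\qquad c=a_1a_2\gamma w\,e_3,\qquad T=\pi/|\gamma| .
\end{equation}

We write a nearby motion as $X=F(t)y$ with $y=x+\eta(t,x)$, and we set
\[ \cD\eta=\pa_t(g\dot\eta)+c\wedge\dot\eta . \]
Then $F^t\ddot X=\cD\eta+Sy$.
Let $p$ and $\Phi$ be the pressure and the gravitational potential at the point $X$, the density being $1$.
With $\phi=p+\Phi+\frac12y\cdot Sy$, the Euler equations become
\begin{equation}\label{eq:euler}
\cD\eta+\nabla\phi=-(D\eta)^t\,\cD\eta,\qquad \det(I+D\eta)=1,
\end{equation}
where $D\eta$ is the Jacobian matrix.
On $S^2$, we impose either a rigid wall or a free surface:
\begin{equation}\label{eq:bc}
\text{(R)}\quad |x+\eta|=1,\qquad\qquad \text{(F)}\quad \phi=\Psi(t,\eta).
\end{equation}
Here
\[ \Psi(t,\eta)(x)=\tfrac12\,y(x)\cdot Sy(x)-\kappa\int_BK\big(y(x)-y(x')\big)\,dx',\qquad K(z)=(z\cdot gz)^{-1/2}, \]
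and $\kappa>0$ is the gravitational constant multiplied by $\det F$.
The function $\phi$ matters only up to a function of time.
In case (F), we require the affine flow to be a solution with positive pressure.
This means that
\begin{equation}\label{eq:pressure}
\nabla\Psi(t,0)=b(t)\,x\ \text{ in } B,\qquad b(t)>0 .
\end{equation}

With $V=\dot\eta$, the linearized equations are
\begin{equation}\label{eq:lin}
\pa_t(gV)+c\wedge V+\nabla\phi=0,\qquad\dv V=0,
\end{equation}
and the conditions on $S^2$ are (see \eqref{eq:Psi1})
\begin{equation}\label{eq:linbc}
\text{(R)}\quad x\cdot V=0,\qquad\qquad\text{(F)}\quad \dot\zeta=x\cdot V,\quad \phi=\Lambda\zeta .
\end{equation}
Here $\zeta=x\cdot\eta$ is the displacement of the surface, and
\[ \Lambda\zeta(x)=b\,\zeta(x)-\kappa\int_{S^2}K(x-x')\,\zeta(x')\,dx' . \]
We will see in \S\ref{ss:degree} that, for each $n\ge0$, this system has a finite-dimensional invariant space of orthogonal polynomials of degree $n$.
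The eigenvalues $\mu$ of the time-$T$ map on this space are the \emph{multipliers of degree $n$}.
We count them with algebraic multiplicity.
A solution starting from an eigenvector is a \emph{mode}, and its growth rate is $T^{-1}\log|\mu|$.

The local theory ignores the boundary, and looks for solutions $V=v(t)e^{i\xi\cdot x}$ with $\xi\in S^2$ and $v\perp\xi$.
Let $g_\xi$ be the compression of $g$ to the plane $\xi^\perp$.
Then $m=g_\xi v$ satisfies
\begin{equation}\label{eq:local}
\dot m=-L(t,\xi)\,m,\qquad L(t,\xi)=(c\cdot\xi)\;\xi\wedge g_\xi^{-1}.
\end{equation}
The matrix $L$ is real and traceless, so the time-$T$ map $M(\xi)$ of \eqref{eq:local} belongs to $SL(2,\R)$.
We denote its eigenvalues by $\mu_\pm(\xi)$.

We call an affine flow \emph{nonlinearly unstable} if there are $\varepsilon>0$ and solutions $\eta^j\in C^2([0,t_j];C^\infty(\overline B))$ of \eqref{eq:euler}--\eqref{eq:bc} with the following two properties.
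The data $(\eta^j,\dot\eta^j)(0)$ tend to $0$ in $C^\infty(\overline B)$, and at time $t_j$ the Eulerian velocity is at $L^2$ distance at least $\varepsilon$ from every affine vector field.
Such a departure cannot be explained by a symmetry, by a relabelling of the particles, or by a drift towards another ellipsoidal motion.

\begin{theorem}\label{theo:main}
Consider the flow \eqref{eq:flow}, with the notation \eqref{eq:w}.
\begin{enumerate}
\item Suppose that $w\notin[w_-,w_+]$. In case \textup{(R)} and in case \textup{(F)}, there is $\theta>0$ such that, for all large $n$, at least $\theta n^2$ multipliers of degree $n$ satisfy $|\mu|>1$. The flow is nonlinearly unstable.
\item Suppose that $w\in[w_-,w_+]$. In case \textup{(R)}, all the multipliers have modulus $1$. If moreover $w\ne w_\pm$, every $L^2$ solution of the linearized problem satisfies $\|V(t)\|_{L^2}\le C\|V(0)\|_{L^2}$ for all $t\in\R$.
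\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{ss:proof}.
It rests on the next two theorems.
They hold in both cases (R) and (F), for every affine flow with periodic metric.

\begin{theorem}\label{theo:weyl}
For every continuous function $f$ on $\C\setminus\{0\}$,
\[ \lim_{n\to\infty}\frac1{n^2}\sum_{\mu\text{ of degree }n}f(\mu)=\frac1{8\pi}\int_{S^2}\big(f(\mu_+(\xi))+f(\mu_-(\xi))\big)\,d\xi . \]
In particular, the largest growth rate $\sigma_n$ in degree $n$ satisfies
\[ \liminf_{n\to\infty}\sigma_n\ge T^{-1}\max_{\xi,\pm}\log|\mu_\pm(\xi)| . \]
\end{theorem}

\begin{theorem}\label{theo:series}
Let $V$ be the velocity of the real part of a mode with growth rate $\sigma>0$, and let $\eta_1=\int_{-\infty}^tV$.
There are $t_0\in\R$ and a solution $\eta\in C^2((-\infty,t_0];C^\infty(\overline B))$ of \eqref{eq:euler}--\eqref{eq:bc} such that, for every $r$,
\[ \|\eta-\eta_1\|_{C^r}+\|\dot\eta-V\|_{C^r}=O(e^{3\sigma t/2})\qquad\text{as }t\to-\infty . \]
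\end{theorem}

\section{Equations on the boundary}\label{sec:boundary}
\subsection{Velocity and pressure}
Let $\cP_n$ be the space of complex polynomials of degree at most $n$, and let $\cE_n$ be the orthogonal complement of $\cP_{n-1}$ in $\cP_n$ for $L^2(B)$.
Its dimension is $d_n=(n+1)(n+2)/2$.
We write $\cH_n$ for the spherical harmonics of degree $n$, identified with homogeneous harmonic polynomials. Thus $\cH_n\subset\cE_n$.

Let $\cW_n$ be the space of fields in $\cE_n^3$ that are tangent to $S^2$.
Let $\cT_n$ be the space of tangent fields on $S^2$ whose components are restrictions of homogeneous polynomials of degree $n$.
Multiplication by $|x|^2$ shows that $\cT_{n-2}\subset\cT_n$.
The map $v\mapsto x\cdot v$ sends the homogeneous fields of degree $n$ onto the homogeneous polynomials of degree $n+1$, so
\[ \dim\cT_n=3d_n-d_{n+1}=n(n+2). \]

\begin{lemma}\label{lem:trace}
Every $f\in\cE_n$ satisfies $\int_{S^2}|f|^2=(2n+3)\int_B|f|^2$.
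Restriction to $S^2$ maps $\cW_n$ onto $\cT_n$, and the elements of $\cW_n$ are divergence free.
\end{lemma}
\begin{proof}
We integrate $\dv(x|f|^2)$ over $B$ and use $x\cdot\nabla f-nf\in\cP_{n-1}$. This gives the identity.
The polynomial $f$ has the parity of $n$, so it agrees on $S^2$ with a homogeneous polynomial of degree $n$.
The resulting map is injective, hence bijective by equality of dimensions.
Finally, if $V\in\cW_n$ and $h\in\cP_n$, then $\int_Bh\dv V=-\int_BV\cdot\nabla h=0$. Therefore $\dv V=0$.
\end{proof}

The second assertion of the next lemma is the theorem of \cite{CV24} on the boundary pressure, in the form that we need.
We give a direct proof.

\begin{lemma}\label{lem:pressure}
Every element of $\cE_n^3$ orthogonal to $\cW_n$ is of the form $\nabla\phi$ with $\phi\in\cP_{n+1}$.
After adding a constant to $\phi$, we have $\phi_{|S^2}\in\cH_{n+1}$.
This restriction vanishes if and only if $\nabla\phi$ is orthogonal to $\nabla\cH_{n+1}$.
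\end{lemma}
\begin{proof}
The sum $\cW_0\oplus\dots\oplus\cW_n\oplus\nabla\cP_{n+1}$ is orthogonal, and its dimension is $\sum_{j\le n}3d_j$.
It is therefore equal to $\cP_n^3$, which proves the first assertion.
For $Y\in\cH_l$, Green's formula gives
\[ \int_B\nabla\phi\cdot\nabla\overline Y=l\int_{S^2}\phi\,\overline Y . \]
The left-hand side vanishes for $l\le n$. The other two assertions follow.
\end{proof}

\subsection{The equations in degree $n$}\label{ss:degree}
Let $\cV_n=\cW_n\oplus\nabla\cH_{n+1}$.
Let $\Pi$ and $\Pi'$ be the orthogonal projectors of $\cE_n^3$ onto $\cW_n$ and $\cV_n$.
The \emph{space of degree $n$} is $\cW_n$ in case (R), and $\cV_n\times\cH_{n+1}$ in case (F).
Its norm is given by $\|V\|^2_{L^2(B)}$ in the first case, and by $\|V\|_{L^2(B)}^2+\|\zeta\|_{L^2(S^2)}^2$ in the second.

For later use, we allow a force $f(t)\in\cE_n^3$ on the right of the first equation in \eqref{eq:lin}.
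In case (F), we also allow a term $\ell(t)\in\cH_{n+1}$ added to $\Lambda\zeta$.
Multiplication by a constant matrix preserves $\cE_n^3$, and $\Lambda$ preserves $\cH_{n+1}$ by Lemma \ref{lem:layer}.
By Lemma \ref{lem:pressure}, an element of the space of degree $n$ solves the linearized problem, for some pressure, if and only if
\begin{align}
\text{(R)}\qquad&\tfrac{d}{dt}(\Pi gV)+\Pi(c\wedge V)=\Pi f,\label{eq:R}\\
\text{(F)}\qquad&\tfrac{d}{dt}(\Pi' gV)+\Pi'(c\wedge V)+\nabla(\Lambda\zeta+\ell)=\Pi'f,\qquad\dot\zeta=x\cdot V.\label{eq:F}
\end{align}
The compressions of $g$ to $\cW_n$ and $\cV_n$ are positive definite.
Hence these are ordinary differential equations with $T$-periodic coefficients.

\begin{lemma}\label{lem:energy}
Suppose that $f=0$ and $\ell=0$.
The propagators of \eqref{eq:R} and \eqref{eq:F} between any two times in $[0,T]$ are bounded uniformly in $n$.
\end{lemma}
\begin{proof}
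In case (F), the scalar product of \eqref{eq:F} with $V$ gives
\[ \tfrac d{dt}\big(\langle gV,V\rangle+\langle\Lambda\zeta,\zeta\rangle\big)=-\langle\dot gV,V\rangle+\langle\dot\Lambda\zeta,\zeta\rangle . \]
By Lemma \ref{lem:layer}, we have $\Lambda=b+O(1/n)$ and $\dot\Lambda=O(1)$ on $\cH_{n+1}$.
Since $b>0$, the differentiated quantity is uniformly equivalent to the squared norm for large $n$.
Gronwall's lemma applies, and the finitely many remaining $n$ only affect the constant.
Case (R) is the same without the terms in $\zeta$.
\end{proof}

\subsection{What do plane waves tell us about the modes?}
We now prove Theorem \ref{theo:weyl}.
Let $P_n$ be the orthogonal projector onto $\cT_n$ in the Hilbert space of square-integrable complex tangent fields on $S^2$.
We regard $g_\xi$, $L(t,\xi)$ and $M(\xi)$ as multiplication operators on this space, the point of the sphere being $\xi$.

We use $m=\Pi gV\in\cW_n$ as an unknown, together with $(I-\Pi)V$ and $\zeta$ in case (F).
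This change of variables is $T$-periodic, and it is bounded with bounded inverse, uniformly in $n$.
Let $\cM_n$ be the time-$T$ map in these variables.
By Lemma \ref{lem:trace}, the normalized restriction identifies $\cW_n$ unitarily with $\cT_n$.
We write $\|\cdot\|_1$ for the trace norm.

\begin{proposition}\label{prop:galerkin}
For every $j\in\mathbb Z$, we have $\|\cM_n^j-P_nM^jP_n\|_1=O(n)$.
In case \textup{(F)}, the operator $P_nM^jP_n$ is extended by zero to the additional variables.
\end{proposition}
\begin{proof}
We start with case (R).
Restriction to $S^2$ commutes with constant matrices, and it multiplies all scalar products on $\cE_n^3$ by the same number.
So $\Pi g\Pi$ becomes $P_ng_\xi P_n$, and \eqref{eq:R} becomes
\[ \dot m=-L_nm,\qquad L_n=P_n\,(c\cdot\xi)\,\xi\wedge(P_ng_\xi P_n)^{-1}\quad\text{on }\cT_n . \]
This is the Galerkin truncation of \eqref{eq:local}.

If $v\in\cT_{n-2}$, both $g_\xi v=gv-(\xi\cdot gv)\xi$ and $(c\cdot\xi)\,\xi\wedge v$ belong to $\cT_n$.
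Hence $L_n=L$ on $g_\xi\cT_{n-2}$, which has codimension $4n$ in $\cT_n$.
Thus $(L_n-L)P_n$ is uniformly bounded and has rank at most $4n$ at each time.
Duhamel's formula gives $\|(\cM_n-M)P_n\|_1=O(n)$.
The identity $\cM_n^{-1}-M^{-1}=M^{-1}(M-\cM_n)\cM_n^{-1}$ on $\cT_n$ gives the same bound for the inverses.
A telescoping sum then gives it for every fixed power.

In case (F), we apply $\Pi$ to \eqref{eq:F} and get $\dot m=-\Pi(c\wedge V)$.
With $V'=(I-\Pi)V\in\nabla\cH_{n+1}$, we have
\[ V=(\Pi g\Pi)^{-1}(m-\Pi gV')+V' . \]
So $\dot m=-L_nm+Z_nV'$, where $Z_n$ is uniformly bounded and has rank at most $2n+3$.
The additional variables span a space of dimension $2(2n+3)$.
By Lemma \ref{lem:energy} and Duhamel's formula, $\cM_n$ differs by $O(n)$ in trace norm from the direct sum of the rigid time-$T$ map and the identity.
The same holds for its powers, as above.
\end{proof}

The last step is a known argument for non-Hermitian perturbations of Hermitian matrices \cite{GS07}.
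It applies here because $M$ is a real $2\times2$ matrix of determinant $1$.

\begin{proof}[Proof of Theorem \ref{theo:weyl}]
Let $\nu_n=n^{-2}\sum\delta_\mu$, the sum being over the multipliers of degree $n$.
By Lemma \ref{lem:energy}, these measures are supported in a fixed annulus $C^{-1}\le|\mu|\le C$. Their masses tend to $1$.
Let $\nu$ be a weak limit of a subsequence.

The space $\cT_n$ is invariant under $O(3)$.
On the diagonal, the kernel of $P_n$ commutes with the stabilizer $O(2)$, so it is a constant multiple of the identity.
Therefore
\[ \tr(P_nM^jP_n)=\frac{n(n+2)}{8\pi}\int_{S^2}\tr M(\xi)^j\,d\xi . \]
With Proposition \ref{prop:galerkin}, this proves the theorem when $f$ is a Laurent polynomial.

Next, $M+M^{-1}=(\tr M)I$ is Hermitian.
By Proposition \ref{prop:galerkin}, the anti-Hermitian part of $\cM_n+\cM_n^{-1}$ has trace norm $O(n)$.
In an orthonormal basis that triangularizes $\cM_n$, its diagonal entries are the numbers $i\operatorname{Im}(\mu+\mu^{-1})$. Hence
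\[ \sum_\mu|\operatorname{Im}(\mu+\mu^{-1})|=O(n). \]
So $\nu$ is supported in the compact set $\Sigma$ formed by the unit circle and the real points of the annulus.
After enlarging $C$, this set also contains all the $\mu_\pm(\xi)$.

The set $\Sigma$ has empty interior, and its complement in the Riemann sphere has two components, which contain $0$ and $\infty$.
By the theorems of Mergelyan and Runge \cite{Gam69}, Laurent polynomials are dense in $C(\Sigma)$.
This identifies $\nu$.
The bound on $\sigma_n$ follows because every $\mu_\pm(\xi)$ belongs to the support of $\nu$.
\end{proof}

\section{Explicit computations}\label{sec:explicit}
In this section, the flow is given by \eqref{eq:S}.
After a reflection and a change of the unit of time, which preserve $w$, we have $\gamma=1$ and $T=\pi$.
The stability diagram of the local equation has been explored in \cite{Cra89,BHL96,LL96b}.
We include proofs because we need statements valid for all values of the parameters.

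\subsection{Wave vector along the axis}\label{ss:axis}
Let $\xi=e_3$, and let $J$ be the rotation by a right angle in the plane.
With $m=R_{-t}\tilde m$, equation \eqref{eq:local} becomes
\begin{equation}\label{eq:pole}
\dot{\tilde m}=JH\tilde m,\qquad H=\diag(1-w/q,\;1-wq),\qquad\det H=w^2-sw+1 .
\end{equation}
Hence $M(e_3)=-e^{\pi JH}$.
The thresholds are such that $\det H=0$ at $w=w_+$ and $\det H=4$ at $w=w_-$.

For any $\xi$, let $\Theta(\xi,m_0)$ be the absolute value of the total angle through which the real solution of \eqref{eq:local} starting from $m_0\ne0$ turns during $[0,\pi]$.
This function is continuous, and it depends on $m_0$ only through the line $\R m_0$.

\begin{lemma}\label{lem:axis}
If $w_-<w<w_+$, then $-1$ is not an eigenvalue of $M(e_3)$.
If $w\notin[w_-,w_+]$, then $\Theta(e_3,m_0)>\pi$ for some $m_0$.
\end{lemma}
\begin{proof}
In the first case, $0<\det H<4$, and the eigenvalues of $M(e_3)$ are $-e^{\pm i\pi\sqrt{\det H}}\ne-1$.

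The signed angle swept by $m$ is that swept by $\tilde m$, minus $\pi$.
The argument of $\tilde m$ solves an autonomous equation, with angular velocity $\tilde m\cdot H\tilde m/|\tilde m|^2$.
If $w>w_+$, then $H$ has a negative entry.
Starting in the corresponding direction, $\tilde m$ sweeps a negative angle, so $m$ sweeps an angle less than $-\pi$.
If $w<w_-$, then $H$ is positive and $\det H>4$.
So $\tilde m$ turns in the positive direction with period less than $\pi$, and $m$ sweeps an angle greater than $\pi$.
\end{proof}

\subsection{Oblique wave vectors}
The next lemma says that the first resonance band never closes.
It is a variant of the classical results on the absence of coexistence for Ince's equation \cite{MW66}, whose role in this problem was noticed in \cite{Wal90}.

\begin{lemma}\label{lem:ince}
If $\xi\ne\pm e_3$, then $M(\xi)\ne-I$.
\end{lemma}
\begin{proof}
Let $z=e^{2it}$.
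The part of the quadratic form $g$ that depends on time is $\frac12(a_1^2-a_2^2)\operatorname{Re}\big(z(v_1+iv_2)^2\big)$.
In an oriented orthonormal basis of $\xi^\perp$, we thus have
\[ g_\xi=g_0+zg_1+z^{-1}\overline{g_1}, \]
where $g_0$ and $g_1$ are symmetric and $\det g_1=0$. Moreover,
\[ \det g_\xi=(\det g)\;\xi\cdot g^{-1}\xi=\alpha+\beta z+\overline\beta z^{-1}, \]
where $\beta$ is a non-zero multiple of $(\xi_1+i\xi_2)^2$.
This function is positive on the unit circle, and the product of its two roots has modulus $1$.
So it has exactly one root $z_1$ in the unit disc, which is simple and non-zero.

Since $Jg_\xi^{-1}=g_\xi J/\det g_\xi$, equation \eqref{eq:local} reads
\[ 2iz\,\frac{dm}{dz}=-(c\cdot\xi)\,\frac{g_\xi J}{\det g_\xi}\,m . \]
In the closed disc, this system has at most simple poles, located at $0$ and $z_1$.
The residues are multiples of $\overline{g_1}J$ and $g_\xi(z_1)J$.
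They have zero trace and zero determinant, so the two local monodromies are unipotent.
The monodromy $M(\xi)$ along the unit circle is therefore a product $U_0U_1$ of two unipotent matrices.
If it were $-I$, then $U_0=-U_1^{-1}$ would have the eigenvalue $-1$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:hyp}
If $w\notin[w_-,w_+]$, there is $\xi\in S^2$ such that $M(\xi)$ has an eigenvalue $\mu<-1$.
\end{proposition}
\begin{proof}
On a meridian arc joining $e_3$ to the equator, consider the relatively open sets
\[ O_1=\{\xi:\min_{m_0}\Theta(\xi,m_0)<\pi\},\qquad O_2=\{\xi:\max_{m_0}\Theta(\xi,m_0)>\pi\}. \]
The equatorial endpoint belongs to $O_1$, because $c\cdot\xi=0$ there.
The pole belongs to $O_2$ by Lemma \ref{lem:axis}.

When $\Theta(\xi,m_0)=\pi$, the vector $m_0$ is an eigenvector of $M(\xi)$ with a negative eigenvalue.
At a point outside $O_1\cup O_2$, this would hold for every $m_0$, so $M(\xi)=-I$.
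By Lemma \ref{lem:ince}, the two sets cover the arc.
The arc is connected, so they have a common point $\xi$.

At this point, $\Theta-\pi$ changes sign on the projective line, and thus vanishes at least twice.
Hence $M(\xi)$ is diagonalizable with negative eigenvalues.
It is not $-I$, since $\Theta(\xi,\cdot)$ is not constant.
As $\det M(\xi)=1$, one eigenvalue is less than $-1$.
\end{proof}

\subsection{The stable range}
We argue as in Krein's theory of the central stability zone \cite{YS75}.
The point is that the relevant quadratic form is positive before any constraint is imposed on the velocity.

\begin{proposition}\label{prop:stable}
If $w_-<w<w_+$, the linear evolution in case \textup{(R)} is bounded in $L^2(B)$, uniformly for $t\in\R$.
\end{proposition}
\begin{proof}
The operator $\mathcal Iv(t)=\frac12\big(\int_0^tv-\int_t^\pi v\big)$ is compact and skew-adjoint on $L^2(0,\pi;\C^3)$.
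So
\[ Q_wv=gv+c\wedge\mathcal Iv \]
defines a self-adjoint compact perturbation of the positive definite operator $g$.
Suppose that $Q_wv=0$.
Then $v_3=0$, and $m=gv$ solves \eqref{eq:local} for $\xi=e_3$, with $m(\pi)=-m(0)$.
By Lemma \ref{lem:axis}, $v=0$.
Thus $Q_w$ is invertible for all $w\in(w_-,w_+)$.
It is positive definite for $w=0$, hence on the whole interval by continuity.

Let $\cW$ be the $L^2$ space of divergence-free fields tangent to $S^2$, and let $\Pi$ now denote the orthogonal projector onto $\cW$.
By integration in $x$, the operator $\mathcal Q=\Pi Q_w$ is bounded and positive definite on $L^2(0,\pi;\cW)$.
Regarding $h\in\cW$ as a constant function of time, we put $\mathcal Nh=\int_0^\pi\mathcal Q^{-1}h\,dt$.
This operator is bounded, self-adjoint and positive definite on $\cW$.

Let $V$ be a solution, $m=\Pi gV$, and $h=\frac12(m(0)+m(\pi))$.
Integrating $\dot m=-\Pi(c\wedge V)$ gives $\mathcal QV=h$ and $m(\pi)-m(0)=-\Pi(c\wedge\mathcal Nh)$.
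Therefore
\[ \langle\mathcal Nm(\pi),m(\pi)\rangle-\langle\mathcal Nm(0),m(0)\rangle=-2\operatorname{Re}\langle\mathcal Nh,\;c\wedge\mathcal Nh\rangle=0 . \]
The time-$\pi$ map preserves a norm equivalent to the $L^2$ norm, and the result follows.
\end{proof}

\section{Nonlinear dynamics}\label{sec:nonlinear}
We prove Theorem \ref{theo:series} with a series of exponentials, as in Lyapunov's first method.
Truncated series of this kind are used in \cite{Gre00}.
The absence of a loss of derivatives in the Lagrangian div-curl recursion is familiar from Taylor series in time \cite{BF17}.
A free surface does cause such a loss.
Here it is compensated, because the term of order $k$ is a polynomial of degree $O(k)$, while two integrations in time gain a factor $k^{-2}$.

\subsection{The formal solution}
Let $n$ be the degree of the mode, or $n=1$ if that degree is $0$.
There are countably many multipliers in all degrees together.
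So we can choose $\tau\in(3\sigma/4,\sigma)$ such that no number $e^{k\tau T}$, $k\ge1$, is the modulus of a multiplier.
We say that a function of $t\le0$ with values in a finite-dimensional space of polynomials has \emph{order $k$} if it is $O(e^{k\tau t})$ together with each of its time derivatives.

Let $\Psi_r$ be the symmetric $r$-linear term in the Taylor expansion of $\Psi$ at $\eta=0$ (see Appendix \ref{app:pot}).
We look for $\eta=\sum_{k\ge1}\eta_k$, with
\begin{equation}\label{eq:orderk}
\cD\eta_k+\nabla\phi_k=f_k:=-\sum_{i+j=k}(D\eta_i)^t\,\cD\eta_j,\qquad\dv\eta_k=h_k .
\end{equation}
Here $-h_k$ collects the quadratic and cubic terms of $\det(I+D\eta)$ whose indices add up to $k$.
The boundary conditions are
\begin{align}
\text{(R)}\quad&x\cdot\eta_k=\rho_k:=-\tfrac12\sum_{i+j=k}\eta_i\cdot\eta_j,\label{eq:orderR}\\
\text{(F)}\quad&\phi_k=\Psi_1\eta_k+\ell_k,\qquad\ell_k:=\sum_{r\ge2}\ \sum_{i_1+\dots+i_r=k}\Psi_r(\eta_{i_1},\dots,\eta_{i_r}).\label{eq:orderF}
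\end{align}
For $k=1$, these equations hold for the field $\eta_1$ of Theorem \ref{theo:series}.

\begin{lemma}\label{lem:formal}
These equations have real solutions such that each $\eta_k$ has order $k$ and degree at most $kn$.
\end{lemma}
\begin{proof}
Suppose that $\eta_1,\dots,\eta_{k-1}$ have been found.
Then $f_k$, $h_k$, $\rho_k$ and $\ell_k$ have order $k$ and degree at most $kn$, and $h_k$ has degree at most $kn-2$.
For $\ell_k$, this follows from Lemma \ref{lem:multi}.

Choose a polynomial $\psi$ of order $k$ and degree at most $kn$ with $\Delta\psi=h_k$.
In case (R), we also want $x\cdot\nabla\psi=\rho_k$ on $S^2$.
This can be arranged by adding a harmonic polynomial, provided that $\int_Bh_k=\int_{S^2}\rho_k$.
To check this equality, consider $y_\epsilon=x+\sum_{i<k}\epsilon^i\eta_i$. By the equations of lower order,
\[ \det Dy_\epsilon=1-\epsilon^kh_k+O(\epsilon^{k+1})\ \text{ in }B,\qquad|y_\epsilon|=1-\epsilon^k\rho_k+O(\epsilon^{k+1})\ \text{ on }S^2 . \]
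Each formula gives the volume of $y_\epsilon(B)$ up to $O(\epsilon^{k+1})$, and the equality follows by comparison.

The field $\eta_k-\nabla\psi$ must then solve the linearized problem with polynomial sources of order $k$.
The force has degree at most $kn$.
In case (F), the boundary source $\Psi_1\nabla\psi+\ell_k$ has degree at most $kn+1$, and its mean value is absorbed in $\phi_k$.
This is a finite number of equations of the form \eqref{eq:R} or \eqref{eq:F}.

We solve them with the Floquet decomposition.
We integrate from $-\infty$ on the generalized eigenspaces where $|\mu|<e^{k\tau T}$, and from $0$ on the others.
By the choice of $\tau$, the solution $V_k$, or $(V_k,\zeta_k)$, has order $k$.
We take its real part and put $\eta_k=\nabla\psi+\int_{-\infty}^tV_k$.
In case (F), we have $\zeta_k=x\cdot\int_{-\infty}^tV_k$ as required, since both sides vanish at $-\infty$ and have the same derivative.
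\end{proof}

\subsection{Convergence}
We set
\[ N_k=\sup_{t\le0}e^{-k\tau t}\|\ddot\eta_k(t)\|_{H^4(B)} . \]
Integration from $-\infty$ gives
\begin{equation}\label{eq:gain}
\|\dot\eta_k\|_{H^4}\le\frac{N_k}{k\tau}e^{k\tau t},\qquad\|\eta_k\|_{H^4}\le\frac{N_k}{k^2\tau^2}e^{k\tau t}.
\end{equation}

\begin{lemma}\label{lem:major}
There are $C$ and $k_0$ such that, for $k\ge k_0$,
\[ N_k\le\sum_{r\ge2}C^r\sum_{i_1+\dots+i_r=k}N_{i_1}\cdots N_{i_r}. \]
\end{lemma}
\begin{proof}
We write $\Sigma_k$ for any expression of the form of the right-hand side, with $C$ independent of $k$.
We omit the common factor $e^{k\tau t}$ from all bounds.
We will apply Theorem \ref{theo:divcurl} to $\ddot\eta_k$, using that $H^3(B)$ and $H^{7/2}(S^2)$ are algebras.

By \eqref{eq:orderk},
\begin{equation}\label{eq:acc}
g\ddot\eta_k=f_k-(\dot g+c\,\wedge)\dot\eta_k-\nabla\phi_k .
\end{equation}
With components denoted by an upper index, $f_k=-\sum_{i+j=k}\sum_l(\cD\eta_j)^l\,\nabla\eta_i^l$.
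Its curl is $-\sum_{i+j=k}\sum_l\nabla(\cD\eta_j)^l\wedge\nabla\eta_i^l$, which contains only first derivatives in $x$.
The same is true of $\dv\ddot\eta_k=\ddot h_k$. Hence
\[ \|\curl(g\ddot\eta_k)\|_{H^3}+\|\dv\ddot\eta_k\|_{H^3}\le CN_k/k+\Sigma_k . \]

In case (R), equation \eqref{eq:orderR} gives $\|x\cdot\ddot\eta_k\|_{H^{7/2}(S^2)}\le\Sigma_k$.

In case (F), we take the vector product of \eqref{eq:acc} with $x$.
The operator $x\wedge\nabla$ is tangential.
Expansion in spherical harmonics shows that a polynomial $P$ of degree at most $d$ satisfies
\[ \|P\|_{H^{\alpha+1}(S^2)}\le C(d+1)\|P\|_{H^\alpha(S^2)} . \]
With \eqref{eq:gain}, this gives $\|x\wedge\nabla\eta_i^l\|_{H^{7/2}}\le CN_i/i$, so $\|x\wedge f_k\|_{H^{7/2}}\le\Sigma_k$.
By Lemma \ref{lem:multi}, we also have
\begin{align*}
\|x\wedge\nabla\Psi_1\eta_k\|_{H^{7/2}}&\le Ck\|\eta_k\|_{H^4}\le CN_k/k,\\
\|x\wedge\nabla\ell_k\|_{H^{7/2}}&\le Ck^2\|\ell_k\|_{H^{5/2}}\le\sum_{r\ge2}C^r\sum_{i_1+\dots+i_r=k}\frac{k^2}{i_1^2\cdots i_r^2}\,N_{i_1}\cdots N_{i_r}.
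\end{align*}
Since $k\le r\,i_1\cdots i_r$, the last expression is at most $\Sigma_k$.
Thus $\|x\wedge g\ddot\eta_k\|_{H^{7/2}}\le CN_k/k+\Sigma_k$.

In both cases, Theorem \ref{theo:divcurl} yields $N_k\le CN_k/k+\Sigma_k$.
The number $N_k$ is finite by Lemma \ref{lem:formal}, so the first term is absorbed for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:series}]
By the implicit function theorem, the equation
\[ G(z)=\sum_{k<k_0}N_kz^k+\frac{C^2G(z)^2}{1-CG(z)},\qquad G(0)=0, \]
has a holomorphic solution near $0$.
By Lemma \ref{lem:major} and induction, its Taylor coefficients dominate the $N_k$.
Hence $N_k\le C_1^k$ for some $C_1$.

Markov's inequality $\|P\|_{C^r(\overline B)}\le C_r\,d^{2r}\|P\|_{C^0(\overline B)}$, valid for $P\in\cP_d$ with $d\ge1$, gives
\[ \|\eta_k\|_{C^r}+\|\dot\eta_k\|_{C^r}+\|\ddot\eta_k\|_{C^r}\le C_r'\,k^{2r}(C_1e^{\tau t})^k . \]
So there is $t_0$ such that $\sum\eta_k$ converges in $C^2((-\infty,t_0];C^r(\overline B))$ for every $r$.
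By \eqref{eq:orderk}, the series $\sum\nabla\phi_k$ converges too.
After decreasing $t_0$, the map $x+\eta$ is a diffeomorphism onto its image, and $\Psi(t,\eta)$ is the sum of its Taylor series.
Summing \eqref{eq:orderk}--\eqref{eq:orderF} gives \eqref{eq:euler}--\eqref{eq:bc}, since $\Psi(t,0)$ is constant on $S^2$.
The terms with $k\ge2$ add up to $O(e^{2\tau t})$, and $2\tau>3\sigma/2$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}\label{ss:proof}
There are three steps.
\begin{enumerate}
\item Let $w\notin[w_-,w_+]$. By Proposition \ref{prop:hyp} and the continuity of $M$, the limit measure in Theorem \ref{theo:weyl} gives positive mass to the open set $\{|\mu|>1\}$. This proves the lower bound $\theta n^2$.

\item Take a growing mode of degree $n\ge2$ with non-zero real part, and let $\eta$ be given by Theorem \ref{theo:series}.
The norm of this real part is comparable to $e^{\sigma t}$.
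In case (F), we have $\zeta=x\cdot\int_{-\infty}^tV$. So in both cases
\[ \limsup_{t\to-\infty}e^{-\sigma t}\|V(t)\|_{L^2}>0 . \]
The Eulerian velocity at $X=Fy$ is $\dot Fy+F\dot\eta$.
Its distance from the affine fields is comparable to the distance in $L^2(B)$ from $\dot\eta$ to the affine functions of $y=x+O(e^{\sigma t})$.
Since $V$ is orthogonal to the affine functions of $x$, the latter distance is $\|V(t)\|_{L^2}+O(e^{3\sigma t/2})$.
It is therefore positive at some time $t_*\le t_0$.

The equations are $T$-periodic, so $\eta^j(t)=\eta(t-jT)$ is a solution on $[0,t_*+jT]$ for large $j$.
Its initial data tend to $0$ in $C^\infty$, and its final distance from the affine fields does not depend on $j$.
This is the nonlinear instability.

\item For $w_-<w<w_+$, part (2) of the theorem is Proposition \ref{prop:stable}. In each degree, the multipliers depend continuously on $w$. So they still have modulus $1$ at $w=w_\pm$. \qed
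\end{enumerate}

\section{The case of Riemann ellipsoids}\label{sec:riemann}
A Riemann ellipsoid of type S is a flow \eqref{eq:S} whose pressure vanishes on the boundary, that is, for which $\nabla\Psi(t,0)=b\,x$ for some $b$.
These ellipsoids are traditionally arranged in sequences along which the ratio $f=\gamma s/\Omega$ of the relative vorticity to $\Omega$ is constant \cite{Cha69}.
The Jacobi sequence is $f=0$, the irrotational sequence is $f=-2$, and the Dedekind sequence is $f=\infty$.

\begin{theorem}\label{theo:riemann}
A Riemann ellipsoid of type S with $a_1>a_2$ and $f\ne0$ has growing modes in every large degree, and is nonlinearly unstable, unless
\[ -2\Big(1+\frac1{q^2}\Big)\le f\le-\frac{4s}{s+\sqrt{s^2+12}} . \]
In particular, it is nonlinearly unstable whenever $f\notin(-4,-4/3)$. This includes every triaxial Dedekind ellipsoid.
\end{theorem}
\begin{proof}
We first check that $b>0$.
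For the flow \eqref{eq:S}, we have $Se_3=0$.
Hence $b=\pa_3^2\Phi$, which is positive because the interior potential of a homogeneous ellipsoid is a strictly convex quadratic function \cite{Cha69}.
So \eqref{eq:pressure} holds, and Theorem \ref{theo:main} applies with $w=s(1+2/f)$.
The condition $w_-\le w\le w_+$ is equivalent to the displayed inequalities.
Since $q>1$ and $s>2$, they imply $-4<f<-4/3$.
\end{proof}

The transposition $F\mapsto F^t$ exchanges the Jacobi and Dedekind ellipsoids, and it preserves the affine dynamics.
It has no counterpart for general perturbations.
For a Jacobi ellipsoid, the metric $g$ is constant, so the limit measure of Theorem \ref{theo:weyl} is carried by the unit circle.
For its Dedekind partner, a positive proportion of the modes grow.

\section{Perspectives}
We have not decided the stability of the self-gravitating ellipsoids inside the band of Theorem \ref{theo:riemann}, where the surface modes may matter.
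For a container, we have proved only linear stability in that band.
Theorem \ref{theo:weyl} also leaves $o(n^2)$ multipliers undescribed.
Thus we do not know whether $\sigma_n$ converges to the local growth rate, or whether modes attached to the wall can grow faster.

Theorems \ref{theo:weyl} and \ref{theo:series} do not require the vorticity to lie along a principal axis.
With the argument of \S\ref{ss:proof}, they show that any affine flow considered in \S\ref{sec:affine} is nonlinearly unstable as soon as $|\tr M(\xi)|>2$ for one $\xi$.
This reduces the question to a $2\times2$ system for precessing containers \cite{Ker93} and for the Riemann ellipsoids of types I, II and III.
For these flows, the system in Lemma \ref{lem:ince} generally has three singular points in the disc, and another argument is needed to show that the resonance band is open.

\appendix
\section{Potentials of the ball}\label{app:pot}
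The Funk transform, which integrates over great circles, is a bijection of the smooth even functions on $S^2$ \cite{Hel99}.
So every even kernel $\tilde K$ that is smooth away from $0$ and homogeneous of degree $-1$ can be written as
\begin{equation}\label{eq:funk}
\tilde K(z)=\int_{S^2}\delta(z\cdot\omega)\,\varpi(\omega)\,d\omega
\end{equation}
with $\varpi$ smooth.
For $\tilde K=K$, we have $\varpi=(2\pi\sqrt{\det g}\;\omega\cdot g^{-1}\omega)^{-1}$.

\begin{lemma}\label{lem:layer}
The operator $\Lambda$ is self-adjoint and preserves each $\cH_l$.
On this space, $\Lambda-b$ and $\dot\Lambda-\dot b$ have norm $O(1/(l+1))$.
\end{lemma}
\begin{proof}
Let $p_l$ be the Legendre polynomial of degree $l$.
For $Y\in\cH_l$ and $x\in S^2$, formula \eqref{eq:funk} and the Funk--Hecke formula give
\[ \int_{S^2}K(x-x')Y(x')\,dx'=2\pi\int_{S^2}p_l(x\cdot\omega)\,\varpi(\omega)Y(\omega)\,d\omega . \]
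This is $8\pi^2/(2l+1)$ times the orthogonal projection of $\varpi Y$ onto $\cH_l$.
\end{proof}

For $\eta$ small in $C^1$, we have $\Psi(t,\eta)=\Psi(t,0)+\sum_{r\ge1}\Psi_r(\eta,\dots,\eta)$.
Here $\Psi_r(\eta_1,\dots,\eta_r)$ is equal to
\begin{equation}\label{eq:Psir}
-\frac\kappa{r!}\int_BD^rK(x-x')\big[\eta_1(x)-\eta_1(x'),\dots,\eta_r(x)-\eta_r(x')\big]\,dx',
\end{equation}
plus $\eta_1\cdot Sx$ if $r=1$, and plus $\frac12\eta_1\cdot S\eta_2$ if $r=2$.
By \eqref{eq:pressure},
\begin{equation}\label{eq:Psi1}
\Psi_1\eta=b\,x\cdot\eta+\kappa\dv\int_BK(x-x')\,\eta(x')\,dx' .
\end{equation}
If $\dv\eta=0$, an integration by parts shows that this equals $\Lambda(x\cdot\eta)$ on $S^2$.

\begin{lemma}\label{lem:multi}
If each $\eta_i$ is a polynomial of degree at most $n_i\ge1$, then $\Psi_r(\eta_1,\dots,\eta_r)$ is a polynomial on $\overline B$ of degree at most $n_1+\dots+n_r+2-r$.
Its coefficients are smooth and periodic in $t$ when the $\eta_i$ are fixed.
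Moreover, with $C$ independent of $r$ and $t$,
\[ \|\Psi_1\eta\|_{H^{7/2}(S^2)}\le C\|\eta\|_{H^4(B)},\qquad\|\Psi_r(\eta_1,\dots,\eta_r)\|_{H^{5/2}(S^2)}\le C^r\prod_i\|\eta_i\|_{H^4(B)} . \]
\end{lemma}
\begin{proof}
The terms containing $S$ satisfy all these assertions. In \eqref{eq:Psir}, we write
\begin{equation}\label{eq:mean}
\eta_i(x)-\eta_i(x')=\int_0^1D\eta_i\big(x'+\lambda(x-x')\big)\,(x-x')\,d\lambda .
\end{equation}
For polynomial $\eta_i$, the integrand of \eqref{eq:Psir} becomes a finite sum of terms $P(x,x')\tilde K(x-x')$.
Here $P$ has degree at most $\sum(n_i-1)$, and $\tilde K$ is as in \eqref{eq:funk} and depends smoothly on $g$.
The integral of a polynomial of degree $d$ over the disc $B\cap\{x'\cdot\omega=h\}$ is a polynomial in $h\in[-1,1]$ of degree at most $d+2$.
With $h=x\cdot\omega$, formula \eqref{eq:funk} proves the assertions on polynomials.
This is the classical theorem of Ferrers, extended to the kernels $\tilde K$.

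The first estimate follows from \eqref{eq:Psi1}.
Indeed, $K$ is a multiple of the fundamental solution of an elliptic operator with constant coefficients, and its volume potential maps $H^j(B)$ into $H^{j+2}(B)$ for integers $j\ge0$ \cite{McL00}.

For the second estimate, we lift functions from $S^2$ to $SO(3)$ by putting $x=Re_3$.
This preserves Sobolev norms, and $H^{5/2}(SO(3))$ is an algebra.
We also put $x'=Rz$ and $\delta=e_3-z$.
By the trace theorem and scaling, the function $R\mapsto D\eta_i(Rz')$ is bounded in $H^{5/2}(SO(3))$ by $C\|\eta_i\|_{H^4(B)}$, uniformly for $z'\in\overline B$.
For small $|z'|$, this uses the embedding of $H^3(B)$ in $C^1(\overline B)$.
So \eqref{eq:mean}, as a function of $R$, has norm at most $C|\delta|\,\|\eta_i\|_{H^4}$.
By Cauchy's estimates, $R\mapsto D^rK(R\delta)/r!$ has norm at most $C^r|\delta|^{-1-r}$ in $C^3(SO(3))$.
We multiply these bounds and integrate $|\delta|^{-1}$ over $z\in B$.
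\end{proof}

\section{The div-curl estimate}
We use the following classical estimate (see \cite{CS17}).

\begin{theorem}\label{theo:divcurl}
Let $g$ range over a compact set of constant positive definite matrices.
There is $C$ such that every $U\in H^4(B;\R^3)$ satisfies
\[ \|U\|_{H^4(B)}\le C\big(\|\curl(gU)\|_{H^3(B)}+\|\dv U\|_{H^3(B)}+\|x\cdot U\|_{H^{7/2}(S^2)}\big). \]
The same holds with $x\wedge gU$ in place of $x\cdot U$.
\end{theorem}

After the change of variables $X=g^{1/2}x$, these are the usual estimates for the field $g^{1/2}U$ on an ellipsoid, with its normal or tangential trace.
No lower-order term is needed, because an ellipsoid is simply connected and has a connected boundary.

\end{document}
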